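\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\sech}{\operatorname{sech}}

\title{$L^2$ stability of the KdV multisolitons under the KP-II flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the line soliton, and more generally every KdV $N$-soliton, is stable under the KP-II flow for arbitrary perturbations in $L^2(\R^2)$, up to a transverse modulation of the positions. The proof combines
\begin{enumerate}
\item a Lyapunov functional built from the mass and from growth rates of the heat operator in the Lax pair,
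\item the convexity of these growth rates with respect to the potential,
\item the modified Miura map, which turns the functional into a sum of squares.
\end{enumerate}
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Kadomtsev--Petviashvili II (KP-II) equation
\begin{equation}\label{kp}
u_t+u_{xxx}-6uu_x+3\partial_x^{-1}u_{yy}=0
\end{equation}
was derived in \cite{KP} to decide whether the soliton of the Korteweg--de Vries (KdV) equation survives perturbations which depend on a second space variable. We answer this question in $L^2(\R^2)$ for all KdV multisolitons. Fix $\lambda_1>\dots>\lambda_N>0$. For $\gamma\in\R^N$ let
\begin{equation}\label{Q}
Q_\gamma=-2\partial_x^2\ln\tau_\gamma,\qquad
\tau_\gamma=\sum_{I\subset\{1,\dots,N\}}a_I\prod_{i\in I}e^{-2\lambda_i(x-\gamma_i)},
\end{equation}
where $a_I$ is the product of $(\lambda_i-\lambda_j)^2/(\lambda_i+\lambda_j)^2$ over all pairs $i<j$ in $I$. If $\gamma_j(t)=\gamma_j^0+4\lambda_j^2t$, then $Q(t)=Q_{\gamma(t)}$ is a solution of \eqref{kp} which is independent of $y$. For $N=1$ it is the line soliton $-2\lambda^2\sech^2(\lambda(x-\gamma^0-4\lambda^2t))$.

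For the KdV equation the problem is well understood. Maddocks and Sachs \cite{MS} proved stability of $N$-solitons in $H^N$. The regularity was lowered to $H^1$ by Martel, Merle and Tsai \cite{MMT}, to $L^2$ by Merle and Vega \cite{MV} for $N=1$ and by Alejo, Mu\~noz and Vega \cite{AMV} for all $N$, and to $H^{-1}$ by Killip and Visan \cite{KV}. These arguments do not carry over to \eqref{kp}. The KP-II Hamiltonian is indefinite, and the soliton has infinite mass in the plane.

Linear stability of the line soliton goes back to \cite{Bur,APS}. Mizumachi and Tzvetkov \cite{MT} proved nonlinear $L^2$ stability on the cylinder $\R\times\mathbb T$ by means of the Miura map. In the plane, orbital stability is false \cite{M1}, because different parts of the crest drift apart. One has to let the parameters depend on $y$. Mizumachi proved stability in this modulational sense, together with asymptotic stability, first for exponentially localized perturbations \cite{M1}. In \cite{M2} he treated more regular perturbations which decay polynomially or lie in $\partial_xL^2$, and which are small in a norm stronger than $L^2$. Pompili \cite{P} obtained modulational stability at $L^2$ regularity for perturbations in a submanifold of codimension one of a weighted space, and expected this restriction to be unnecessary.

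Much less is known about multisolitons. Mizumachi \cite{M3} proved linear stability of elastic $2$-line solitons. Wu \cite{W} obtained $L^\infty$ bounds by inverse scattering for perturbations in Sobolev spaces based on $L^1$. Modulational stability of multisolitons in $L^2(\R^2)$ is listed as open in \cite{P}, and we know of no result for any $N\ge2$.

\medskip

We call $u$ a \emph{regular solution} on a time interval containing $0$ if $u=Q(t)+g_x$, where $g$ is continuous in time with values in $H^k(\R^2)$ for every $k$, and \eqref{kp} holds with $\partial_x^{-1}u_{yy}=g_{yy}$. We call $u$ a \emph{solution} if there are regular solutions $u^n$ with $u^n-u\to0$ in $L^2(\R^2)$, locally uniformly in time.

Molinet, Saut and Tzvetkov \cite{MST} proved global well-posedness for $u(0)-Q(0)\in H^k(\R^2)$, $k\ge0$. By Duhamel's formula their solutions are regular for data in the dense set $Q(0)+\partial_xH^\infty$, so all of them are solutions in our sense. Their theorem is formulated for a travelling wave, that is, for $N=1$. The background enters their argument through bounds on it and its derivatives in $L^\infty$ and $L^2_xL^\infty_{t,y}$ on bounded time intervals, and these hold for every $N$. The proofs below do not use the Cauchy theory.

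\begin{theorem}\label{main}
Let $N\ge1$. There are $C,\varepsilon_0>0$, depending only on $\lambda_1,\dots,\lambda_N$, with the following property. Let $u$ be a real solution of \eqref{kp} and $\varepsilon=\|u(0)-Q_{\gamma^0}\|_{L^2(\R^2)}$. Then for all $t$
\begin{equation}\label{strip}
\int_\R\ \inf_{\gamma\in\R^N}\|u(t)-Q_\gamma\|^2_{L^2(\R\times(y-1,y+1))}\,dy\le C\varepsilon^2 .
\end{equation}
If $\varepsilon\le\varepsilon_0$, there is a $C^1$ function $\gamma(t,y)$ with values in $\R^N$ such that for all $t$
\begin{equation}\label{mod1}
\|u(t,x,y)-Q_{\gamma(t,y)}(x)\|_{L^2(\R^2)}\le C\varepsilon
\end{equation}
and, for $1\le j\le N$,
\begin{equation}\label{mod2}
\|\partial_y\gamma_j(t)\|_{L^2\cap L^\infty(\R)}+\|\partial_t\gamma_j(t)-4\lambda_j^2\|_{L^2\cap L^\infty(\R)}\le C\varepsilon .
\end{equation}
\end{theorem}

Estimate \eqref{strip} requires no smallness. The constants do not depend on $\gamma^0$, so the solitons may collide, and the amplitudes need not be modulated. The Galilean symmetry of \eqref{kp} gives the same result for parallel solitons of any common slope. We do not prove asymptotic stability, and we do not treat multisolitons whose crests have different slopes.

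Our starting point is the work of Klaus, Koch and Liu \cite{KKL} on the KdV hierarchy. They replace the polynomial Hamiltonians by finite linear combinations of spectral quantities of the Lax operator. They then use the modified Miura map
\begin{equation}\label{miura}
\omega\mapsto\omega'+2\kappa\omega+\omega^2
\end{equation}
as a global change of coordinates, with uniform Lipschitz bounds, in which these quantities become squared $L^2$ norms. We apply this scheme to the Lax operator $\partial_y-\partial_x^2+u$ of \eqref{kp}. Three observations make it work.
\begin{enumerate}
\item The growth rate in $y$ of $j$-dimensional volumes under the heat flow $\psi_y=\psi_{xx}-u\psi$ is conserved by KP-II, up to boundary terms.
\item This growth rate is convex in $u$. This bounds the Lyapunov functional from above by $\varepsilon^2$.
\item It is at most the integral in $y$ of the spectral bound of the individual slices $u(\cdot,y)$. This bounds the functional from below by a one-dimensional energy, which the Miura map shows to be coercive.
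\end{enumerate}

Several tools are classical. The convexity rests on the positivity found by Karlin and McGregor \cite{KM}, and is in the spirit of Kingman's theorem \cite{Ki}. Related comparisons for principal exponents of parabolic equations appear in \cite{HSV}. The one-dimensional energy is nonnegative by the Zakharov--Faddeev trace formula \cite{ZF}, which we use through the commutation argument of Benguria and Loss \cite{BL}. For its coercivity when $N=1$ compare \cite{CFL}. Uniform estimates for the addition of solitons were obtained for NLS and mKdV by Koch and Tataru \cite{KT}.

\section{Proof of Theorem \ref{main}}

We first state five results whose proofs are postponed, and then deduce the theorem from them. All functions are real. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\R)$ or $L^2(\R^j)$. Constants depend only on $\lambda_1,\dots,\lambda_N$ unless stated otherwise.

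\subsection{The energy of a slice}
For $q\in L^2(\R)$ let $H_q=-\partial^2+q$. We denote its negative eigenvalues by $-\mu_1(q)^2<-\mu_2(q)^2<\cdots$ with $\mu_j>0$, and complete the list by zeros if it is finite. Define
\begin{equation}\label{E}
\E(q)=\|q\|^2-8\sum_{j=1}^N\lambda_j\mu_j(q)^2+\frac83\sum_{j=1}^N\lambda_j^3 .
\end{equation}

\begin{proposition}\label{slice}
A) For every $q\in L^2(\R)$ we have $\E(q)\ge0$ and $\|q\|^2\le C(1+\E(q))$, and there is $\gamma\in\R^N$ with $\|q-Q_\gamma\|^2\le C\E(q)$.

B) The negative eigenvalues of $H_{Q_\gamma}$ are $-\lambda_1^2,\dots,-\lambda_N^2$. If $\phi_j$ are the normalized eigenfunctions, then
\begin{equation}\label{traces}
\|Q_\gamma\|^2=\frac{16}3\sum_j\lambda_j^3,\qquad Q_\gamma=-4\sum_j\lambda_j\phi_j^2 .
\end{equation}
\end{proposition}

The family of multisolitons is not compact modulo translations, but its parametrization is uniformly nondegenerate.

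\begin{proposition}\label{manifold}
All derivatives of $Q_\gamma$ with respect to $x$ and $\gamma$ are bounded in $L^2\cap L^\infty$, uniformly in $\gamma$. We have $\partial_{\gamma_i}Q_\gamma=\partial_xh_i$ with $\|h_i\|\le C$. Moreover
\begin{equation}\label{bilip}
c\min\{1,|\gamma-\tilde\gamma|\}\le\|Q_\gamma-Q_{\tilde\gamma}\|_{H^{-2}}\le\|Q_\gamma-Q_{\tilde\gamma}\|\le C\min\{1,|\gamma-\tilde\gamma|\}.
\end{equation}
\end{proposition}

\subsection{The generating functions of the heat operator}
Let $\mathcal A_j\subset L^2(\R^j)$ be the space of antisymmetric functions, and let $H_q^{(j)}=-\Delta+\sum_{i=1}^jq(x_i)$ act on it. By the min-max principle
\begin{equation}\label{kyfan}
H_q^{(j)}\ge-\sum_{i\le j}\mu_i(q)^2 .
\end{equation}
Let $u(x,y)$ be smooth with bounded derivatives and let $Y>0$. Let $U$ be the solution operator of $\psi_y=-H_{u(\cdot,y)}\psi$ from $y=-Y$ to $y=Y$. Its exterior power $\wedge^jU$ is the solution operator of
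\begin{equation}\label{heat}
\Psi_y=-H^{(j)}_{u(\cdot,y)}\Psi\quad\text{in }\mathcal A_j .
\end{equation}
We set $T_j(u)=\ln\|\wedge^jU\|_{\mathcal A_j\to\mathcal A_j}$. With $\lambda_{N+1}=0$ and $\beta_j=\lambda_j-\lambda_{j+1}>0$, the Lyapunov functional is
\begin{equation}\label{F}
\F_Y(u)=\int_{-Y}^Y\Big(\|u(\cdot,y)\|^2+\frac83\sum_j\lambda_j^3\Big)dy-8\sum_{j=1}^N\beta_jT_j(u).
\end{equation}
We will use repeatedly that $\sum_j\beta_j\sum_{i\le j}b_i=\sum_i\lambda_ib_i$ for any numbers $b_i$.

\begin{proposition}\label{conservation}
Let $u=Q+g_x$ be a regular solution and $w=g_y$. Then for $t\ge0$, and similarly for $t\le 0$,
\[
|\F_Y(u(t))-\F_Y(u(0))|\le C\sum_\pm\int_0^t\big(\|u\|_{L^2_x}\|w\|_{L^2_x}+\|w\|_{L^\infty_x}\big)(s,\pm Y)\,ds .
\]
\end{proposition}

\begin{proposition}\label{convex}
Let $f\in H^\infty(\R^2)$, $\gamma\in\R^N$ and $j\le N$. Then
\[
T_j(Q_\gamma+f)\ge\sum_{i\le j}\int_{-Y}^Y\big(\lambda_i^2-\langle f(\cdot,y),\phi_i^2\rangle\big)\,dy .
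\]
\end{proposition}

Suppose that $\Psi$ solves \eqref{heat} with values in $H^\infty(\R^j)$ and does not vanish for any $y$. Put $\hat\Psi=\Psi/\|\Psi\|$. We define its \emph{density} and its \emph{defect} by
\begin{align*}
\rho_j(x,y)&=j\int\hat\Psi(y;x,x_2,\dots,x_j)^2\,dx_2\cdots dx_j,\\
d_j(y)&=\big\langle H^{(j)}_{u(\cdot,y)}\hat\Psi,\hat\Psi\big\rangle+\sum_{i\le j}\mu_i(u(\cdot,y))^2 .
\end{align*}
The defect is nonnegative by \eqref{kyfan}. It controls the motion of the density.

\begin{lemma}\label{slow}
If $j\le N$, then $\|\partial_y\rho_j(\cdot,y)\|_{H^{-2}}\le C\big(d_j(y)^{1/2}+d_j(y)\big)$.
\end{lemma}

\subsection{The stability estimate}
Let
\[
\delta(t,y)=\inf_\gamma\|u(t)-Q_\gamma\|_{L^2(\R\times(y-1,y+1))}.
\]
The following theorem contains \eqref{strip}.

\begin{theorem}\label{lyap}
Every solution satisfies, for all $t$,
\[
\int_\R\E(u(t,\cdot,y))\,dy\le\varepsilon^2,\qquad\|\delta(t,\cdot)\|_{L^2\cap L^\infty(\R)}\le C\varepsilon .
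\]
\end{theorem}

\begin{proof}
The energy $\E$ is continuous and nonnegative on $L^2(\R)$, and $\delta(t,y)$ is a Lipschitz function of $u(t)\in Q(t)+L^2(\R^2)$. By Fatou's lemma we may therefore assume that $u$ is regular.

\smallskip\noindent
{\bf Step 1: The functional at time zero.}
Let $f=u(0)-Q_{\gamma^0}$. By Proposition \ref{convex}, $\F_Y(u(0))$ is at most the integral over $(-Y,Y)$ of
\[
\|Q_{\gamma^0}\|^2+\Big(\frac83-8\Big)\sum_j\lambda_j^3+2\Big\langle f,Q_{\gamma^0}+4\sum_j\lambda_j\phi_j^2\Big\rangle+\|f(\cdot,y)\|^2 .
\]
By \eqref{traces} only the last term remains. Hence $\F_Y(u(0))\le\varepsilon^2$ for every $Y$.

\smallskip\noindent
{\bf Step 2: Conservation.}
Fix $t$. The functions $w(s)$, with $s$ between $0$ and $t$, form a compact subset of $H^2(\R^2)\subset C_0(\R_y;H^1(\R_x))$. Thus the right hand side in Proposition \ref{conservation} tends to zero as $Y\to\infty$, and
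\begin{equation}\label{limsup}
\limsup_{Y\to\infty}\F_Y(u(t))\le\varepsilon^2 .
\end{equation}

\smallskip\noindent
{\bf Step 3: A nonnegative density.}
We drop $t$ and write $u(y)=u(t,\cdot,y)$. Let $\eta>0$. For each $j\le N$ choose a solution $\Psi_j$ of \eqref{heat} with data in $H^\infty\cap\mathcal A_j$ such that
\[
T_j(u)-\eta\le\ln\frac{\|\Psi_j(Y)\|}{\|\Psi_j(-Y)\|}=-\int_{-Y}^Y\big\langle H^{(j)}_{u(y)}\hat\Psi_j,\hat\Psi_j\big\rangle\,dy .
\]
Since $\Psi_j(Y)\ne0$, it vanishes nowhere on $[-Y,Y]$. Let $\rho_j$ and $d_j$ be its density and defect, and put $\rho=\sum_j\beta_j\rho_j$. For $q\in L^2(\R)$ define
\[
D(q,y)=\|q\|^2+8\sum_j\beta_j\big\langle H_q^{(j)}\hat\Psi_j(y),\hat\Psi_j(y)\big\rangle+\frac83\sum_j\lambda_j^3 ,
\]
and let $D(y)=D(u(y),y)$. Then
\begin{equation}\label{D}
D(y)=\E(u(y))+8\sum_j\beta_jd_j(y),\qquad\int_{-Y}^YD(y)\,dy\le\F_Y(u)+8\lambda_1\eta .
\end{equation}
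Letting $\eta\to0$ and then $Y\to\infty$, we obtain the first claim from \eqref{limsup}.

By \eqref{kyfan} we have $D(q,y)\ge\E(q)\ge0$ for \emph{every} $q$. On the other hand, $D(q,y)$ equals $\|q\|^2+8\langle q,\rho(y)\rangle$ plus a term independent of $q$. Completing the square gives $D(q,y)=\|q+4\rho(y)\|^2+D(-4\rho(y),y)$. Therefore
\begin{equation}\label{square}
\|u(y)+4\rho(y)\|^2\le D(y).
\end{equation}

\smallskip\noindent
{\bf Step 4: From slices to strips.}
Let $J\subset(-Y,Y)$ be an interval of length $2$ and $m=\int_JD\,dy$. We claim that
\begin{equation}\label{local}
\inf_\gamma\int_J\|u(y)-Q_\gamma\|^2\,dy\le Cm .
\end{equation}
If $m\ge1$ this follows from $\|u(y)\|^2\le C(1+D(y))$. Let $m\le1$. By Lemma \ref{slow} and the Cauchy--Schwarz inequality,
\[
\|\rho(y)-\rho(y')\|_{H^{-2}}\le C\sqrt m\qquad\text{for }y,y'\in J .
\]
For each $y$, Proposition \ref{slice} provides a multisoliton $Q^y$ with $\|u(y)-Q^y\|^2\le CD(y)$. Choose $y_0\in J$ with $D(y_0)\le m$. By \eqref{bilip} and \eqref{square},
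\[
\|Q^y-Q^{y_0}\|\le C\|Q^y-Q^{y_0}\|_{H^{-2}}\le C\big(\sqrt{D(y)}+\sqrt m\big).
\]
Hence $\|u(y)-Q^{y_0}\|^2\le C(D(y)+m)$ on $J$, which gives \eqref{local}.

Combining \eqref{D} and \eqref{local}, and letting $\eta\to0$, we arrive at
\[
\sup_{|y|<Y-1}\delta(y)^2+\int_{|y|<Y-1}\delta(y)^2\,dy\le C\F_Y(u).
\]
The second claim follows from \eqref{limsup}.
\end{proof}

\begin{remark}
Estimate \eqref{strip} also holds on $\R\times(\R/L\mathbb Z)$, with $\varepsilon$ and the integral taken over one period and with $C$ independent of $L$. Indeed, take $Y=nL$. Step 1 gives the bound $2n\varepsilon^2$, and the error in Proposition \ref{conservation} does not depend on $n$. Divide by $2n$ and let $n\to\infty$.
\end{remark}

\subsection{The modulation parameters}
We now prove \eqref{mod1} and \eqref{mod2}. By \eqref{bilip} the Gram matrix $G_{ij}=\langle\partial_{\gamma_i}Q_\gamma,\partial_{\gamma_j}Q_\gamma\rangle$ is uniformly positive definite. Suppose that $q\in L^2(\R)$ has distance less than a small constant $r$ from the set of multisolitons. Again by \eqref{bilip}, all $\gamma$ with $\|q-Q_\gamma\|\le r$ lie in one ball of radius $Cr$. On this ball the Hessian of $\frac12\|q-Q_\gamma\|^2$ is
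\[
A_{ij}=G_{ij}-\langle q-Q_\gamma,\partial_{\gamma_i}\partial_{\gamma_j}Q_\gamma\rangle ,
\]
which is uniformly positive definite. Hence there is a unique minimizer $\Gamma(q)$. By the implicit function theorem $\Gamma$ is smooth, with uniformly bounded derivative.

Fix $\chi\in C_c^\infty(-1,1)$ with integral $1$, and let a bar denote convolution with $\chi$ in $y$. Comparing $u$ with an optimal multisoliton on the strip around $y$, and using $\int\chi'=\int\chi''=0$, we find
\[
\inf_\gamma\|\bar u(t,y)-Q_\gamma\|+\|\bar u_y(t,y)\|+\|\bar u_{yy}(t,y)\|\le C\delta(t,y)\le C\varepsilon .
\]
If $\varepsilon_0$ is small we may define $\gamma(t,y)=\Gamma(\bar u(t,y))$. Then $|\gamma_y|\le C\delta$. The multisoliton $Q_{\gamma(t,y)}$ is within $C\delta(t,y)$ of the optimal one for the strip, so that
\begin{equation}\label{near}
\int_{y-1}^{y+1}\|u(t,\cdot,y')-Q_{\gamma(t,y)}\|^2\,dy'\le C\delta(t,y)^2 .
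\end{equation}
For $|y'-y|\le1$ we also have $\|Q_{\gamma(t,y')}-Q_{\gamma(t,y)}\|^2\le C\int_{y-1}^{y+1}|\gamma_y|^2$. Integration in $y$ yields \eqref{mod1}.

It remains to bound $\gamma_t$. Let $u$ be regular and abbreviate $Q=Q_{\gamma(t,y)}$. We differentiate $\langle\bar u-Q,\partial_{\gamma_i}Q\rangle=0$ in $t$ and use \eqref{kp}:
\begin{equation}\label{gammat}
\sum_jA_{ij}\partial_t\gamma_j=\langle\bar u,\partial_x^3\partial_{\gamma_i}Q\rangle-3\langle\overline{u^2},\partial_x\partial_{\gamma_i}Q\rangle+3\langle\bar u_{yy},h_i\rangle .
\end{equation}
By \eqref{near}, $\|\bar u-Q\|+\|\overline{u^2}-Q^2\|_{L^1}\le C\delta$. Since $-Q_{xxx}+6QQ_x=\sum_j4\lambda_j^2\partial_{\gamma_j}Q$, the right hand side of \eqref{gammat} equals $\sum_j4\lambda_j^2G_{ij}+O(\delta)$. As $A=G+O(\delta)$, we get $|\partial_t\gamma_j-4\lambda_j^2|\le C\delta$.

All terms of \eqref{gammat} are continuous functions of $u\in Q(t)+L^2(\R^2)$. Thus \eqref{gammat} extends to all solutions, and $\gamma\in C^1$. Now \eqref{mod2} follows from Theorem \ref{lyap}. This completes the proof of Theorem \ref{main}. \qed

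\subsection{Outline of the text}
Section \ref{sec:heat} deals with the heat operator and contains the proofs of Propositions \ref{conservation} and \ref{convex} and of Lemma \ref{slow}. In Section \ref{sec:miura} we derive Proposition \ref{slice} from the Miura map. Section \ref{sec:manifold} is devoted to Proposition \ref{manifold}.

\section{The heat operator}\label{sec:heat}

\subsection{Proof of Proposition \ref{conservation}}
We have $w_x=u_y$ and $u_t+u_{xxx}-6uu_x+3w_y=0$. Multiplication by $2u$ and integration in $x$ give
\[
\partial_t\int u^2\,dx=-6\int uw_y\,dx=-6\,\partial_y\int uw\,dx .
\]
This bounds the change of the first term in \eqref{F}.

For the second term we use the Lax pair \cite{Dr}. Let
\[
B=-4\partial_x^3+3(u\partial_x+\partial_xu)+3w .
\]
A direct computation shows that
\[
[\partial_t-B,\partial_y+H_u]=u_t+u_{xxx}-6uu_x+3w_y=0 .
\]
The coefficients of $B$ are smooth with bounded derivatives, and $B-3w$ is skew-symmetric. By the standard energy estimates, $\psi_t=B(t,\pm Y)\psi$ has an invertible solution operator $S_\pm(t)$ on $L^2(\R)$ which preserves $H^\infty$. It satisfies
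\[
\ln\|S_\pm(t)\|,\ \ln\|S_\pm(t)^{-1}\|\le3\int_0^t\|w(s,\cdot,\pm Y)\|_{L^\infty}\,ds .
\]
Given $\psi_0\in H^\infty$, let $\psi(t,y)$ solve $(\partial_y+H_u)\psi=0$ with $\psi(t,-Y)=S_-(t)\psi_0$. Then $\psi_t-B\psi$ solves the same heat equation and vanishes at $y=-Y$. So it vanishes for all $y\ge-Y$, and $\psi(t,Y)=S_+(t)\psi(0,Y)$. In other words,
\[
U(t)=S_+(t)\,U(0)\,S_-(t)^{-1}.
\]
We take exterior powers and use $\|\wedge^jS\|\le\|S\|^j$ to conclude that
\[
|T_j(u(t))-T_j(u(0))|\le3j\sum_\pm\int_0^t\|w(s,\cdot,\pm Y)\|_{L^\infty}\,ds .\qed
\]

\subsection{Proof of Proposition \ref{convex}}
Restriction to the chamber $W=\{x_1<\dots<x_j\}$ identifies $\mathcal A_j$ with $L^2(W)$, and the antisymmetric $H^1$ functions with $H^1_0(W)$. Thus \eqref{heat} is a heat equation in $W$ with Dirichlet boundary conditions. The normalized determinant $\Phi=\phi_1\wedge\dots\wedge\phi_j$ is the ground state of $H^{(j)}_{Q_\gamma}$. It therefore has one sign in $W$.

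Let $U_\theta$ be the solution operator for the potential $Q_\gamma+\theta f$, and set $Z(\theta)=\langle\Phi,\wedge^jU_\theta\Phi\rangle$. The Feynman--Kac formula for Brownian motion killed at $\partial W$ gives
\[
Z(\theta)=\int\exp\Big(-\theta\sum_{i=1}^j\int_{-Y}^Yf(X_i(y),y)\,dy\Big)\,d\nu(X).
\]
Here $\nu$ is a finite measure on paths which does not depend on $\theta$. It is positive because $\Phi$ has one sign. By H\"older's inequality $\ln Z$ is convex, and hence
\[
T_j(Q_\gamma+f)\ge\ln Z(1)\ge\ln Z(0)+\frac{Z'(0)}{Z(0)} .
\]
Since $\Phi$ is an eigenfunction, $\ln Z(0)=2Y\sum_{i\le j}\lambda_i^2$. Duhamel's formula gives
\[
\frac{Z'(0)}{Z(0)}=-\int_{-Y}^Y\Big\langle\sum_if(x_i,y)\Phi,\Phi\Big\rangle\,dy=-\sum_{i\le j}\int_{-Y}^Y\langle f(\cdot,y),\phi_i^2\rangle\,dy .\qed
\]

\subsection{Proof of Lemma \ref{slow}}
Let $|\zeta|,|\zeta'|\le1$ on $\R$. Put
\[
K=H^{(j)}_{u(\cdot,y)}+\sum_{i\le j}\mu_i^2\ge0,\qquad X=\sum_{i=1}^j\zeta(x_i)-\int\zeta\rho_j\,dx .
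\]
Then $|X|\le2N$, $|\nabla X|^2\le N$, $\langle X\hat\Psi,\hat\Psi\rangle=0$ and $\langle K\hat\Psi,\hat\Psi\rangle=d_j$. Since $\hat\Psi_y=-(K-d_j)\hat\Psi$,
\[
\frac d{dy}\int\zeta\rho_j\,dx=-2\langle X\hat\Psi,K\hat\Psi\rangle .
\]
For $|s|\le1/(4N)$ the function $b=(1+sX)^{1/2}$ is symmetric, so $b\hat\Psi\in\mathcal A_j$. Moreover $|\nabla b|^2\le Ns^2/2$. An integration by parts gives
\[
0\le\langle K(b\hat\Psi),b\hat\Psi\rangle=\langle b^2\hat\Psi,K\hat\Psi\rangle+\big\||\nabla b|\hat\Psi\big\|^2\le d_j+s\langle X\hat\Psi,K\hat\Psi\rangle+\frac N2s^2 .
\]
Using both signs of $s$ we obtain $|\langle X\hat\Psi,K\hat\Psi\rangle|\le d_j/|s|+N|s|/2$. We choose $|s|=\min\{d_j^{1/2},1/(4N)\}$, or let $s\to0$ if $d_j=0$. The lemma follows because $H^2(\R)\subset W^{1,\infty}(\R)$. \qed

\section{The Miura map and the energy of a slice}\label{sec:miura}

\subsection{Uniform estimates}
For $R\ge1$ let $\mathcal P_R$ be the set of pairs $(p,\kappa)\in L^2(\R)\times\R$ with
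\[
\|p\|\le R,\qquad R^{-1}\le\kappa\le R,\qquad H_p+\kappa^2\ge R^{-1}.
\]
In this subsection constants depend only on $R$. By \cite[Section 4]{KKL}, for $\kappa>0$ the map \eqref{miura} is a bijection from $H^1(\R)$ onto the set of $p\in L^2(\R)$ for which $H_p+\kappa^2$ is positive definite. Applying this also to $p(-x)$, we obtain $\omega_\pm\in H^1$ such that $v_\pm=\pm\kappa+\omega_\pm$ solve
\begin{equation}\label{riccati}
v'+v^2=p+\kappa^2 .
\end{equation}
The next lemma is a version of the estimates of \cite{KKL}. At this regularity it has a short proof.

\begin{lemma}\label{lipmiura}
The maps $\mathcal P_R\ni(p,\kappa)\mapsto\omega_\pm\in H^1$ are bounded and Lipschitz continuous.
\end{lemma}

\begin{proof}
Each of $v_\pm$ has equal limits at both ends of $\R$, so that $\int v_\pm'(v_\pm^2-\kappa^2)\,dx=0$. By \eqref{riccati},
\[
\|v_\pm'\|^2+\|v_\pm^2-\kappa^2\|^2=\|p\|^2 .
\]
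The function $1/(v_+-v_-)$ is the diagonal Green's function of $H_p+\kappa^2$. It is positive and uniformly bounded, since the quadratic form of this operator dominates a multiple of the squared $H^1$ norm. Thus $v_+-v_-\ge2c>0$.

Where $v_+\ge-\kappa+c$ we have $c|\omega_+|\le|v_+^2-\kappa^2|$. Elsewhere $v_-\le-\kappa-c$, and $c|\omega_+|\le c(\kappa-v_-)\le v_-^2-\kappa^2$. Hence $\|\omega_+\|_{H^1}\le C$.

For two pairs, the difference $h=\omega_+-\tilde\omega_+$ satisfies
\[
h'+(2\kappa+\omega_++\tilde\omega_+)h=p-\tilde p-2(\kappa-\tilde\kappa)\tilde\omega_+ .
\]
We solve this equation from $-\infty$. By the $L^2$ bounds, the integral kernel is at most $Ce^{-\kappa(x-x')}$ for $x'<x$. Young's inequality bounds $h$ in $L^2$, and the equation then bounds $h'$. The case of $\omega_-$ follows by reflection.
\end{proof}

For $x_0\in\R$ let $\psi_\pm=\exp\int_{x_0}^xv_\pm$. These functions solve $(H_p+\kappa^2)\psi=0$. We define the Crum transformation
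\[
\B(p,\kappa,x_0)=p-2\partial_x^2\ln(\psi_++\psi_-).
\]
The quotient $\psi_+/\psi_-$ increases from $0$ to $\infty$. Hence every positive solution of $(H_p+\kappa^2)\psi=0$ which grows at both ends is a multiple of $\psi_++\psi_-$ for a suitable $x_0$.

\begin{lemma}\label{lipcrum}
For $(p,\kappa),(\tilde p,\tilde\kappa)\in\mathcal P_R$ and all $x_0\in\R$,
\[
\|\B(p,\kappa,x_0)-\B(\tilde p,\tilde\kappa,x_0)\|\le C\big(\|p-\tilde p\|+|\kappa-\tilde\kappa|\big).
\]
\end{lemma}

\begin{proof}
Let $\theta=\frac12\int_{x_0}^x(v_+-v_-)$. Then
\[
\partial_x^2\ln(\psi_++\psi_-)=\frac{\omega_+'+\omega_-'}2+\frac{\omega_+'-\omega_-'}2\tanh\theta+\Big(\kappa+\frac{\omega_+-\omega_-}2\Big)^2\sech^2\theta .
\]
Put $\eta=\|p-\tilde p\|+|\kappa-\tilde\kappa|$. Both $\theta$ and $\tilde\theta$ have the sign of $x-x_0$ and modulus at least $c|x-x_0|$. By Lemma \ref{lipmiura}, $|\theta-\tilde\theta|\le C\eta|x-x_0|$. Consequently
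\[
|\tanh\theta-\tanh\tilde\theta|+|\sech^2\theta-\sech^2\tilde\theta|\le C\eta e^{-c|x-x_0|}.
\]
The claim now follows from Lemma \ref{lipmiura}.
\end{proof}

\subsection{Proof of Proposition \ref{slice}}
We use the classical description of the reflectionless potentials \cite{DT}. The functions \eqref{Q} are exactly the potentials $P_0$ obtained from the recursion
\begin{equation}\label{chain}
P_N=0,\qquad P_{j-1}=\B(P_j,\lambda_j,x_j),\qquad x_1,\dots,x_N\in\R .
\end{equation}
The negative eigenvalues of $H_{P_j}$ are $-\lambda_{j+1}^2,\dots,-\lambda_N^2$.

\smallskip\noindent
{\bf Step 1: Removing an eigenvalue.}
Let $q\in L^2$ with $\mu=\mu_1(q)>0$. Let $\phi>0$ be the ground state and $v=-\phi'/\phi$. If $a$ is large, the potential $q1_{(a,\infty)}$ is small and lies in the range of \eqref{miura} with $\kappa=\mu$. On $(a,\infty)$, $\phi$ is a multiple of the corresponding solution $\psi_-$. Arguing in the same way at $-\infty$, we see that $v\mp\mu\in H^1(\R_\pm)$.

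Put $p=q+2v'\in L^2$. Then
\[
q=-v'+v^2-\mu^2,\qquad p=v'+v^2-\mu^2 ,
\]
and hence
\begin{equation}\label{drop}
\|q\|^2-\|p\|^2=-4\int v'(v^2-\mu^2)\,dx=\frac{16}3\mu^3 .
\end{equation}
With $A=\partial+v$ we have $H_q+\mu^2=A^*A$ and $H_p+\mu^2=AA^*$, and $A^*$ is injective on $L^2$. Therefore $\mu_j(p)=\mu_{j+1}(q)$ for all $j$. Finally, $1/\phi$ is a positive solution of $(H_p+\mu^2)\psi=0$ which grows at both ends. Thus $q=\B(p,\mu,x_0)$ for some $x_0$.

\smallskip\noindent
{\bf Step 2: The sum of squares.}
Let $\mu_j=\mu_j(q)$. Starting from $q_0=q$ we apply Step 1 $N$ times, and set $q_j=q_{j-1}$ if $\mu_j=0$. By \eqref{drop},
\[
\|q\|^2=\|q_N\|^2+\frac{16}3\sum_{j\le N}\mu_j^3 .
\]
Inserting this in \eqref{E} gives
\begin{equation}\label{sos}
\E(q)=\|q_N\|^2+\frac83\sum_{j=1}^N(\mu_j-\lambda_j)^2(2\mu_j+\lambda_j).
\end{equation}
Hence $\E(q)\ge0$ and $\|q\|^2\le C(1+\E(q))$.

\smallskip\noindent
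{\bf Step 3: Coercivity.}
Let $c_0>0$ be small. If $\E(q)\ge c_0$, then Step 2 gives $\|q-Q_\gamma\|^2\le C\E(q)$ for any $\gamma$. Suppose that $\E(q)\le c_0$. By \eqref{sos},
\[
\|q_N\|+\sum_{j\le N}|\mu_j-\lambda_j|\le C\E(q)^{1/2}.
\]
Moreover $\mu_{N+1}=\mu_1(q_N)$ is small, by \eqref{drop} applied to $q_N$. So the gaps $\mu_j^2-\mu_{j+1}^2$, $j\le N$, are bounded from below, and all pairs $(q_j,\mu_j)$ lie in a fixed set $\mathcal P_R$.

By Step 1, $q_{j-1}=\B(q_j,\mu_j,x_j)$ for some $x_j$. Define $P_j$ by \eqref{chain} with these $x_j$. After enlarging $R$, the pairs $(P_j,\lambda_j)$ also lie in $\mathcal P_R$. Applying Lemma \ref{lipcrum} $N$ times, we obtain
\[
\|q-P_0\|\le C\Big(\|q_N\|+\sum_{j\le N}|\mu_j-\lambda_j|\Big)\le C\E(q)^{1/2}.
\]
This proves A).

\smallskip\noindent
{\bf Step 4: The multisolitons.}
For $q=Q_\gamma$, Step 1 reverses \eqref{chain}. Thus $q_N=0$, $\|Q_\gamma\|^2=\frac{16}3\sum\lambda_j^3$ and $\E(Q_\gamma)=0$. So $Q_\gamma$ minimizes $\E$. Its eigenvalues are simple, and the variational derivative of $\mu_j^2$ is $-\phi_j^2$. The Euler--Lagrange equation reads $2Q_\gamma+8\sum_j\lambda_j\phi_j^2=0$. This proves B). \qed

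\section{The family of multisolitons}\label{sec:manifold}

In this section we prove Proposition \ref{manifold}.

\subsection{Upper bounds}
Let $p_I$ be the summand with index $I$ in \eqref{Q}, divided by $\tau_\gamma$, and let $\pi_i=\sum_{I\ni i}p_I$. Every derivative of $p_I$ in $x$ and $\gamma$ is bounded by a multiple of $p_I$. Since $\sum_Ip_I=1$, every derivative of $\pi_i$ of positive order is bounded by a multiple of $\min\{\pi_i,1-\pi_i\}$. The $a_I$ are positive constants, so this minimum is at most $Ce^{-2\lambda_i|x-\gamma_i|}$. Now
\[
Q_\gamma=4\sum_i\lambda_i\partial_x\pi_i,\qquad\partial_{\gamma_i}Q_\gamma=\partial_x\big(-4\lambda_i\partial_x\pi_i\big).
\]
This gives all assertions except the first inequality in \eqref{bilip}.

\subsection{The lower bound}
We first describe the possible limits. Suppose that each component of a sequence $\gamma^n$ converges in $[-\infty,\infty]$. Let $J$ be the set of indices with a finite limit, and $J_+$ the set of indices with limit $+\infty$. Dividing $\tau_{\gamma^n}$ by its summand with index $J_+$ does not change $Q_{\gamma^n}$. We see that $Q_{\gamma^n}$ converges locally uniformly to the multisoliton $Q^J_{\gamma^\infty}$ with parameters $(\lambda_i)_{i\in J}$ and positions
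\[
\gamma_i^\infty=\lim_n\gamma_i^n+\frac1{\lambda_i}\sum_{l\in J_+}\ln\Big|\frac{\lambda_i-\lambda_l}{\lambda_i+\lambda_l}\Big|,\qquad i\in J .
\]
The derivatives in $\gamma_i$ converge as well, to those of $Q^J$ if $i\in J$ and to zero otherwise. The limit determines $J$ through its eigenvalues.

Suppose that the lower bound fails. Then there are $\gamma^n$ and $z^n\ne0$ with
\begin{equation}\label{fail}
\|Q_{\gamma^n+z^n}-Q_{\gamma^n}\|_{H^{-2}}=o\big(\min\{1,|z^n|\}\big).
\end{equation}
We pass to subsequences freely. Fix $k$ and translate so that $\gamma_k^n=0$. By \eqref{fail}, the sequences $Q_{\gamma^n}$ and $Q_{\gamma^n+z^n}$ have the same limit, and hence the same set $J\ni k$. Thus $z_k^n$ is bounded. Repeating this for each $k$, we may assume that $|z^n|\to s\in[0,\infty)$ and $z^n/|z^n|\to e$.

Choose $k$ with $e_k\ne0$, and translate again so that $\gamma_k^n=0$. We divide \eqref{fail} by $|z^n|$ and pass to the limit. With $e$ restricted to $J$, we obtain
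\[
Q^J_{\gamma^\infty+se}-Q^J_{\gamma^\infty}=0\quad\text{if }s>0,\qquad e\cdot\nabla_\gamma Q^J_{\gamma^\infty}=0\quad\text{if }s=0 .
\]
Two integrations from $x=+\infty$, where $\ln\tau^J$ decays exponentially, give the same identity for $\tau^J$ in place of $Q^J$.

Among the indices $i\in J$ with $e_i\ne0$, take the one for which $\lambda_i$ is smallest. A summand of $\tau^J$ contributes to the identity only if its index set $I$ contains some $l$ with $e_l\ne0$. In that case $\sum_{l\in I}\lambda_l\ge\lambda_i$, with equality only for $I=\{i\}$. Therefore the coefficient of $e^{-2\lambda_ix}$ on the left hand side does not vanish. This contradiction proves \eqref{bilip}. \qed

\end{document}
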